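# Multiple ground states for nonlocal scalar field equations with convex nonlinearities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $(-\Delta)^su+u=g(u)$ in $\mathbb R^N$, with $0<s<1$. For a subcritical pure power, Frank, Lenzmann and Silvestre proved that the ground state is unique and nondegenerate, and they left other nonlinearities as an open problem. We show that both conclusions fail for a sum of two subcritical powers whenever $N<4s$. For every $N$ and $s$, we also construct smooth convex nonlinearities with arbitrarily many ground states. On the line, for $s\ge\frac12$, the nonlinearity can be a polynomial with nonnegative coefficients. This last result holds for a class of nonlocal operators that includes the Benjamin–Ono and intermediate long wave operators, although for $-d^2/dx^2$ uniqueness holds for every nonlinearity. The proofs combine a gap estimate for ground states, a test function that detects nonlocality and the Poincaré–Miranda theorem.

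## 1. Introduction

Uniqueness and nondegeneracy of ground states underlie the stability and blow-up theory of solitary waves. For $-u''+u=g(u)$ on the line, the first integral shows that there is at most one positive decaying solution up to translations, whatever the locally Lipschitz function $g$ is [3]. This argument is lost for nonlocal operators. We ask whether its conclusion survives when $g$ is convex, or a sum of powers.

Our equation is
$$(-\Delta)^su+u=g(u),\qquad u>0,\qquad u\in H^s(\mathbb R^N),\tag{1.1}$$
where $N\ge1$, $0<s<1$ and $(-\Delta)^s$ has symbol $|\xi|^{2s}$. Put
$$p^*=\frac{N+2s}{N-2s}\quad\text{if }N>2s,\qquad p^*=\infty\quad\text{if }N\le2s.$$
A *ground state* is a positive solution that minimizes the action
$$I(u)=\frac12\int\big(|(-\Delta)^{s/2}u|^2+u^2\big)-\int G(u),\qquad G(y)=\int_0^yg,$$
among all positive solutions. For the nonlinearities considered here, ground states have Morse index one. A solution is *nondegenerate* if the kernel of $(-\Delta)^s+1-g'(u)$ is spanned by $\partial_1u,\dots,\partial_Nu$. Solutions are always counted up to translations.

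The basic result is due to Frank and Lenzmann [9] on the line, and to Frank, Lenzmann and Silvestre [10] in the following general form.

**Theorem A.** *If $g(y)=y^p$ with $1<p<p^*$, then (1.1) has exactly one solution of Morse index one, and this solution is nondegenerate.*

The extension of Theorem A to other nonlinearities is posed as an open problem in [10]; see also [11, 12]. Convex nonlinearities are the natural class for it. The oscillation theorem of [10] requires a radially nondecreasing potential, and convexity gives this property for $1-g'(u)$. We prove that the extension to this class is false for every $N$ and $s$.

### Related results

Amick and Toland [2] proved uniqueness for the Benjamin–Ono equation, where $N=1$, $s=\frac12$ and $g(y)=y^2$. Beyond pure powers, Bhakta, Das and Ganguly [4] treated two powers when one coefficient is small.

Li and Song [12] proved uniqueness and nondegeneracy of ground states for sums of powers with nearby exponents. On the line they obtained wider ranges, including all exponents up to $3$ when $s\ge\frac12$. Jiang, Zeng and Zhou [11] proved uniqueness of all positive solutions on the line under a concavity condition. For $s>\frac12$ it covers sums of powers with exponents in $[r-1,2r-1]$, where $2\le r\le\frac1{1-s}$. We know of no earlier counterexample with $s<1$ and convex $g$.

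For the Laplacian in $\mathbb R^3$, Dávila, del Pino and Guerra [6] found three positive solutions for two powers $1<q<3$ and $p$ close to $5$. This is the closest local result. The critical case $p=5$ is studied in [1, 19]. Song and Zou [18] proved uniqueness for all pairs of subcritical powers when $N\ge5$, and they expect it to fail when $N=2$. Cortázar, García-Huidobro and Herreros [5] produced several positive solutions by increasing the nonlinearity abruptly at prescribed heights. None of these multiplicity phenomena occurs for the Laplacian in dimension one.

### The competing states

The model case is
$$(-\Delta)^su+u=u^q+\lambda u^p,\qquad 1<q<p<p^*,\quad\lambda>0.\tag{1.2}$$
By scaling, it is equivalent to $(-\Delta)^su+\omega u=u^q+u^p$ with $\lambda=\omega^{(p-q)/(q-1)}$.

For small $\lambda$ the ground state is governed by the lower power. If $p$ is close to $p^*$, the upper power supports a second state, with a core at a much smaller scale. This state has lower action when $\lambda$ is large. We show that no ground state is intermediate between the two types, so both types occur for some value of $\lambda$.

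### The main results

**Theorem 1.1.** *Let $N<4s$ and $1<q<p^*-2$. There is $p_0\in(q,p^*)$ such that, for each $p\in(p_0,p^*)$, there is $\lambda_p>0$ with the following properties.*

1. *Two ground states. For $\lambda=\lambda_p$, equation (1.2) has two ground states $u_p$ and $v_p$ with different $L^2$ norms.*
2. *Three solutions. For all $\lambda$ in a neighborhood of $\lambda_p$, equation (1.2) has at least three positive radial solutions.*
3. *Degeneracy. For some $\lambda\ge\lambda_p$, equation (1.2) has a degenerate positive solution of Morse index one.*

The condition $N<4s$ is equivalent to $p^*>3$. It covers $N=1$ with $s>\frac14$, $N=2$ with $s>\frac12$, and $N=3$ with $s>\frac34$. If $N=1$ and $s\ge\frac12$, every $q>1$ is allowed.

On the line we treat Fourier multipliers $\mathcal L$ with symbol
$$m(\xi)=\kappa\xi^2+\int_{\mathbb R}(1-\cos\xi z)\,k(z)\,dz,\qquad \liminf_{|\xi|\to\infty}\frac{m(\xi)}{|\xi|}>0.\tag{1.3}$$
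Here $\kappa\ge0$, and $k$ is positive, even, nonincreasing on $(0,\infty)$ and satisfies $\int\min\{1,z^2\}k<\infty$. Examples are:

- $(-\Delta)^s$ with $\frac12\le s<1$;
- $-d^2/dx^2+\varepsilon(-\Delta)^s$ with any $\varepsilon>0$ and $0<s<1$;
- the intermediate long wave operator, with $m(\xi)=\xi\coth\xi-1$ and $k(z)=\frac\pi4\sinh^{-2}(\pi z/2)$.

Ground states are defined as before, in the form domain of $\mathcal L$.

**Theorem 1.2.** *Let $\mathcal L$ be as in (1.3), $q>1$ and $n\ge2$. There are exponents $q<p_2<\dots<p_n$ and coefficients $a_2,\dots,a_n>0$ such that*
$$\mathcal Lu+u=u^q+\sum_{j=2}^na_ju^{p_j}\qquad\text{in }\mathbb R$$
*has at least $n$ ground states. Each $p_j$ can be any number above a threshold determined by $\mathcal L$ and the preceding exponents.*

**Theorem 1.3.** *Let $N\ge1$, $0<s<1$, $1<q<p^*$ and $n\ge1$. There is a convex function $g\in C^1([0,\infty))\cap C^\infty((0,\infty))$, with*
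$$y^q\le g(y)\le Cy^q,\qquad yg'(y)\ge qg(y),$$
*such that (1.1) has at least $n$ ground states.*

The next statement describes the two ground states of Theorem 1.1. We write $|u|_r$ for the $L^r$ norm, and $\|u\|^2=|(-\Delta)^{s/2}u|_2^2+|u|_2^2$. Let $Q$ be the radial ground state for $g(y)=y^q$.

**Corollary 1.4.** *The radial ground states constructed in Theorem 1.1 behave as follows when $p\uparrow p^*$.*

1. *If $N>2s$, then $|u_p|_2/\|u_p\|$ stays bounded away from zero. The functions $w_p=v_p/\|v_p\|$ satisfy $|w_p|_2^2=O(p^*-p)$ and are asymptotically optimal in the Sobolev inequality.*
2. *If $N=1$ and $s=\frac12$, then $u_p\to Q$ and $v_p\rightharpoonup0$ in $H^s$, and $v_p(0)\to\infty$.*
3. *If $N=1$ and $s>\frac12$, then $u_p\to Q$ in $H^s$ and $\lambda_p^{-1/p}$ has a finite limit $\overline h>Q(0)$. Along subsequences $v_p\to v$ in $H^s$, where*
$$(-\Delta)^sv+v=v^q+\mu\delta_0,\qquad\mu>0,\qquad v(0)=\overline h.$$

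Taking $q=2$ and integer exponents in Theorem 1.2 gives a statement about dispersive waves.

**Corollary 1.5.** *Let $\mathcal L$ be the Benjamin–Ono or the intermediate long wave operator. For every $n$ there is a polynomial $g(y)=y^2+\cdots$ with nonnegative coefficients such that $u_t+(g(u)-\mathcal Lu)_x=0$ has at least $n$ positive solitary waves with the same speed and the same action.*

**Remark 1.6.** Several cases remain open.

- We do not decide uniqueness for arbitrary sums of subcritical powers when $N\ge4s$. For $s=1$ it is known when $N\ge5$ and there are two powers [18].
- For $2s<N<4s$, we do not cover $q\ge p^*-2$.
- We give no explicit value of $p_0$ and no upper bound on the number of solutions.
- The degenerate solution in Theorem 1.1 is a ground state in the Morse index sense of [10]. We do not claim that it has least action.

### Main contributions

(a) Theorem 1.3 answers the question of [10] negatively for convex nonlinearities, in all dimensions and for all orders. Theorem 1.1 shows that restrictions on the exponents, such as those in [11, 12], are necessary when $N<4s$.

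(b) For $N=1$ and $s>\frac12$, bounded sets of $H^s$ are bounded in $L^\infty$, so bubbling is impossible. Nonuniqueness is caused instead by the strict inequality in Lemma 4.1, whose proof uses the jump kernel. An arbitrarily small nonlocal term added to $-d^2/dx^2$ is enough.

(c) For $2s<N<4s$, we obtain the fractional counterpart of the three solutions of [6], together with two solutions of least action. No Lyapunov–Schmidt reduction is needed.

### Main difficulties and outline of the proof

(i) *Separating the states.* For $N>2s$, we combine the Pohozaev identity with an estimate of $L^r$ norms by the $L^2$ norm. The estimate requires $2<r<\frac N{N-2s}$, which explains the condition $N<4s$.

(ii) *Bounded energy spaces.* A large power $(u/h)^p$ acts only on functions that reach the height $h$. We need a height above all existing ground states at which this term still lowers the least action. We find it by perturbing a ground state $Q$ in the direction $-|Q'|$.

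(iii) *Keeping the earlier states.* A new power changes the actions of the states already constructed. All coefficients must therefore be chosen together, and we do this with the Poincaré–Miranda theorem.

The tools include the potential well of Payne and Sattinger [15] and a three critical points argument in the spirit of Pucci and Serrin [16]. Large exponents are known to produce concentration [17] or point sources [8] in other problems. For nonuniqueness obtained from a change of regime along a family of ground states, see also [7].

Section 2 contains the variational framework and the coexistence principle. Sections 3 and 4 separate the states for nearly critical and for large exponents, respectively. The theorems are deduced in Section 5. Standard facts on rearrangement, regularity and deformation are proved in Appendix A.

## 2. Variational formulation and the set of ground states

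We work in one of two settings:

- **(F)** $\mathcal L=(-\Delta)^s$ on $\mathbb R^N$, with $N>2s$ and $2^*=p^*+1$;
- **(L)** $N=1$, $\mathcal L$ is as in (1.3), and $p^*=\infty$.

Together they include $(-\Delta)^s$ for all $N$ and $s$. In both settings the quadratic form of $\mathcal L$ is
$$\mathcal E(u)=\kappa\int|\nabla u|^2+\frac12\iint(u(x)-u(x'))^2k(x-x')\,dx\,dx',$$
with $\kappa=0$ and $k(z)=c_{N,s}|z|^{-N-2s}$ in (F). Let $H$ be the form domain, with norm $\|u\|^2=\mathcal E(u)+|u|_2^2$. It embeds in $L^r$ for finite $r\in[2,p^*+1]$, and $C_c^\infty$ is dense in it.

Let $\mathcal C\subset H$ be the closed convex cone of nonnegative, radial, nonincreasing functions. Distinct elements of $\mathcal C$ are never translates of each other.

### 2.1. The Nehari manifold

Fix $1<q\le P<p^*$. We use functions $\psi\in C^1(\mathbb R)$ that vanish on $(-\infty,0]$ and satisfy
$$0\le q\psi(y)\le y\psi'(y)\le C(y^q+y^P)\qquad(y>0).\tag{2.1}$$
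Such a function is *admissible* if it is positive on $(0,\infty)$. A *family* consists of admissible functions $g_t=\sum_ja_j(t)\psi_j$. Here the sum is finite, each $\psi_j$ satisfies (2.1), and the $a_j\ge0$ are continuous on a compact metric space $T$.

For admissible $g$, set
$$I(u)=\tfrac12\|u\|^2-\int G(u),\qquad J(u)=I'(u)u=\|u\|^2-\int g(u)u.$$
Then $I\in C^2(H)$, and (2.1) gives
$$I(u)-\frac{J(u)}{q+1}\ge\beta\|u\|^2,\qquad\beta=\frac12-\frac1{q+1}.\tag{2.2}$$

The function $g(y)/y^q$ is nondecreasing. Hence, if $u_+\ne0$, there is a unique $\tau(u)>0$ such that $J(\tau u)$ is positive for $0<\tau<\tau(u)$ and negative for $\tau>\tau(u)$. The point $\pi(u)=\tau(u)u$ maximizes $I$ on the ray through $u$. It depends continuously on $u$ and on the parameter of a family.

Define
$$\mathcal N=\{u\ne0:J(u)=0\},\qquad\mathcal M=\mathcal N\cap\mathcal C,\qquad c=\inf_{\mathcal N}I,\qquad\mathcal G=\{u\in\mathcal M:I(u)=c\}.$$
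By Proposition A.1(i), $c=\inf_{\mathcal M}I$. Increasing $g$ does not increase $c$. For a family we write $I_t$, $J_t$, $c(t)$, $\mathcal G(t)$, and so on.

**Lemma 2.1 (Compactness).** *Let $g_t$ be a family. Suppose that $t_i\to t$, $u_i\in\mathcal C\setminus\{0\}$, and*
$$J_{t_i}(u_i)=o(\|u_i\|^2),\qquad\limsup I_{t_i}(u_i)\le c(t).$$
*Then a subsequence converges in $H$ to an element of $\mathcal G(t)$. Moreover, $c(t)$ is positive and continuous, each $\mathcal G(t)$ is a nonempty set of ground states, and*
$$\mathcal Z=\{(t,u):t\in T,\ u\in\mathcal G(t)\}$$
*is compact.*

*Proof.* The sequence is bounded by (2.2). It is bounded away from zero because
$$(1-o(1))\|u_i\|^2=\int g_{t_i}(u_i)u_i\le C\|u_i\|^{q+1}.$$
By Proposition A.1(ii), we may assume that $u_i\rightharpoonup u$ and that the nonlinear integrals converge. Thus
$$\int g_t(u)u=\lim\|u_i\|^2\ge\|u\|^2,$$
and the limit is positive. So $u\ne0$ and $\tau=\tau_t(u)\le1$.

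The function $\Theta(y)=\frac12yg_t(y)-G_t(y)$ is strictly increasing on $[0,\infty)$. Therefore
$$c(t)\le I_t(\tau u)=\int\Theta(\tau u)\le\int\Theta(u)=\lim\big(I_{t_i}-\tfrac12J_{t_i}\big)(u_i)\le c(t).$$
Hence $\tau=1$, $\|u_i\|\to\|u\|$ and $u\in\mathcal G(t)$.

Applying this to a minimizing sequence gives $\mathcal G(t)\ne\emptyset$ and $c(t)>0$. On $\mathcal N$ we have $J'(u)u\le-(q-1)\|u\|^2$, so the Lagrange multiplier of a minimizer vanishes. Elements of $\mathcal G(t)$ are therefore solutions, and they are positive by Lemma A.2. They are ground states because every positive solution lies on $\mathcal N$. Minimality on this hypersurface also shows that their Morse index is one.

The function $c$ is an infimum of the continuous functions $t\mapsto I_t(\pi_t(v))$, so it is upper semicontinuous. The first assertion then applies to any $u_i\in\mathcal G(t_i)$. This gives the continuity of $c$ and the compactness of $\mathcal Z$. ∎

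### 2.2. Coexistence

Let $T=[0,1]^{n-1}$, with coordinates $t_2,\dots,t_n$. We call a family *$n$-split* if $\mathcal Z$ is a disjoint union of compact sets $Z_1,\dots,Z_n$ such that
$$t_j>0\ \text{ on }Z_j,\qquad t_j<1\ \text{ on }Z_1\qquad(2\le j\le n).\tag{2.3}$$
A single admissible function is a $1$-split family.

**Lemma 2.2.** *For an $n$-split family there are $t\in(0,1)^{n-1}$ and $u_1,\dots,u_n$ with $(t,u_j)\in Z_j$ for every $j$.*

*Proof.* The projections $T_j$ of the sets $Z_j$ are compact and cover $T$. Put $\varphi_j=(\varepsilon-\operatorname{dist}(\cdot,T_j))_+$, with $\varphi_j=0$ if $T_j$ is empty. For small $\varepsilon>0$, (2.3) gives
$$\varphi_j-\varphi_1\le0\ \text{ on }\{t_j=0\},\qquad\varphi_j-\varphi_1\ge0\ \text{ on }\{t_j=1\}.$$
The Poincaré–Miranda theorem [14] states that $n-1$ continuous functions with these signs on opposite faces have a common zero $t$. Some $\varphi_j(t)$ equals $\varepsilon$, so all of them do. Thus $t\in\bigcap T_j$, and $t$ is interior by (2.3). ∎

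### 2.3. A third solution

**Proposition 2.3.** *Suppose that $\mathcal G(t^0)$ is the disjoint union of nonempty compact sets $Y_1,Y_2$. Then $\mathcal M_t$ contains at least three solutions for every $t$ close to $t^0$.*

*Proof.* Let $4\rho=\operatorname{dist}(Y_1,Y_2)$. By Lemma 2.1, there is $E>c(t^0)$ such that, for $t$ close to $t^0$,
$$\{u\in\mathcal M_t:I_t(u)\le E\}=X_1\cup X_2,$$
where $X_j$ is the part within distance $\rho$ of $Y_j$. Projecting a point of $Y_j$ onto $\mathcal M_t$ shows that $\inf_{X_j}I_t<E$, if $t$ is close enough to $t^0$.

The map $\eta$ of Lemma A.3 sends each $X_j$ into itself. By (A.1), the gradient tends to zero along a minimizing sequence in $X_j$. We obtain solutions $v_j\in X_j$ with $I_t(v_j)<E$.

The projection of the segment from $v_1$ to $v_2$ is a path in $\mathcal M_t$. Let $d$ be the infimum of $\max I_t$ over all paths in $\mathcal M_t$ with these endpoints. Every such path leaves $X_1\cup X_2$, so $d\ge E$.

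Suppose that $\mathcal M_t$ contains no solution of action $d$. By Lemma A.3, the gradient is then bounded away from zero on $\mathcal M_t\cap\{|I_t-d|\le\varepsilon\}$ for some $\varepsilon>0$. Applying the map of that lemma, for the level $d+1$, to an almost optimal path lowers its maximum below $d$. This is a contradiction. ∎

## 3. The nearly critical problem

In this section $\mathcal L=(-\Delta)^s$ and $g(y)=y_+^q+\lambda y_+^p$, with $\lambda\ge0$. Set
$$A_r=\frac N{r+1}-\frac{N-2s}2.$$

**Lemma 3.1 (Pohozaev identity).** *For every $N$ and $s$, each $u\in\mathcal G$ satisfies*
$$c=\frac sN\mathcal E(u),\qquad s|u|_2^2=A_q\int u^{q+1}+A_p\lambda\int u^{p+1}.\tag{3.1}$$

*Proof.* The function $F(\tau,\rho)=I(\tau u(\cdot/\rho))$ is smooth, and its maximum in $\tau$ is nondegenerate. The maximum value is smallest at $\rho=1$, where it is attained at $\tau=1$. Hence
$$0=\partial_\rho F(1,1)=\frac{N-2s}2\mathcal E(u)+\frac N2|u|_2^2-N\int G(u).$$
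Combine this with $I(u)=c$ and $J(u)=0$. ∎

For the rest of the section assume
$$2s<N<4s,\qquad1<q<p^*-2,\qquad q<p<p^*.$$
Constants do not depend on $p$ or $\lambda$. Note that $0<A_p\le C(p^*-p)$.

Fix $\varphi\in\mathcal C$ with $\varphi\ge1$ on a set of measure one. We have $c\le\max_\tau I(\tau\varphi)$. Dropping either of the two powers and using (2.2) gives
$$\|u\|\le C,\qquad\lambda\|u\|^{p-1}\le C\qquad(u\in\mathcal G).\tag{3.2}$$
For $u\in\mathcal G$ define
$$w=\frac u{\|u\|},\qquad\sigma=|w|_2\in(0,1],\qquad\theta=\frac{\lambda\int u^{p+1}}{\|u\|^2}\in[0,1].$$
In these variables, the second identity in (3.1) reads
$$s\sigma^2=A_q\|u\|^{q-1}\int w^{q+1}+A_p\theta.\tag{3.3}$$

**Lemma 3.2 (Gap estimate).** *There is $\sigma_0>0$ such that every $u\in\mathcal G$ with $\sigma\le\sigma_0$ satisfies $s\sigma^2\le2A_p\theta$.*

*Proof.* *Step 1. An $L^r$ bound.* Since $u\in\mathcal C$, we have $u\le C\sigma\|u\|$ outside the unit ball $B$. By (3.2), $g(u)\le C\sigma^{q-1}u\le\frac12u$ there, if $\sigma_0$ is small.

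Write $u=K*g(u)$, where $K$ is the resolvent kernel described in Appendix A, and put $M=\int_Bg(u)$. On $B$ we have $u\ge M\inf_{|z|\le2}K(z)$. Thus $M\le C|u|_2$.

For $2<r<2^*/2=N/(N-2s)$, Young's inequality and $|K|_1=1$ give
$$|u|_r\le|K|_rM+\tfrac12|u|_r.$$
Since $u\in L^r$, it follows that $|w|_r\le C_r\sigma$.

*Step 2. The lower power.* We claim that $\int w^{q+1}\le C\sigma^{2+\gamma}$ for some $\gamma>0$. If $q+1<2^*/2$, take $r=q+1$. Otherwise, interpolation with $|w|_{2^*}\le C$ gives
$$\int w^{q+1}\le C_r\,\sigma^{r(2^*-q-1)/(2^*-r)}.$$
As $r\uparrow2^*/2$, the exponent tends to $p^*-q>2$. This proves the claim.

By (3.2) and (3.3), $s\sigma^2\le C\sigma^{2+\gamma}+A_p\theta$. Decreasing $\sigma_0$ completes the proof. ∎

**Proposition 3.3.** *There is $\Lambda>0$ such that, for $p$ close to $p^*$, the family $y_+^q+t\Lambda y_+^p$, $t\in[0,1]$, is $2$-split, with*
$$Z_1=\{\sigma\ge\sigma_0\},\qquad Z_2=\{\sigma\le\sigma_0/2\}.$$

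*Proof.* Take $p$ so that $8A_p\le s\sigma_0^2$. By Lemma 3.2, the two closed sets cover $\mathcal Z$. On $Z_2$ the same lemma gives $\theta>0$, so $t>0$. For $t=1$ and $\Lambda\ge1$, (3.2) and (3.3) give
$$s\sigma^2\le C\Lambda^{-(q-1)/(p^*-1)}+A_p.$$
This is smaller than $s\sigma_0^2$ when $\Lambda$ is large. Hence $t<1$ on $Z_1$. ∎

## 4. The potential well and large exponents

We divide setting (L) into two cases:
$$\textbf{(L1)}\quad\int_{\mathbb R}\frac{d\xi}{1+m(\xi)}<\infty,\qquad\qquad\textbf{(L2)}\quad\int_{\mathbb R}\frac{d\xi}{1+m(\xi)}=\infty.$$
For $(-\Delta)^s$ these correspond to $s>\frac12$ and $s=\frac12$.

In (L1), the Cauchy–Schwarz inequality shows that $H$ embeds continuously in $C_0(\mathbb R)$. In (L2) and (F), there are continuous functions in $H$ with arbitrarily small norm and arbitrarily large value at the origin. To see this, take $\widehat\varphi=\mathbf 1_{\{|\xi|<R\}}/(1+m)$, with $m=|\xi|^{2s}$ in (F). Then $\varphi(0)/\|\varphi\|\to\infty$ as $R\to\infty$.

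### 4.1. The height of the well

For admissible $g$, the potential well is the open set
$$\mathcal W=\{u\in H:J(u)>0,\ I(u)<c\}.$$
It is bounded by (2.2), and it contains every nonzero function of small norm. Define
$$\underline h=\max_{Q\in\mathcal G}Q(0),\qquad\overline h=\sup\{v(0):v\in\mathcal W\text{ is continuous}\}.$$
The maximum exists by Lemmas 2.1 and A.2.

**Lemma 4.1.** *In both settings (F) and (L), $\underline h<\overline h$.*

*Proof.* In (F) and (L2) we have $\overline h=\infty$. Assume (L1), and choose $Q\in\mathcal G$ with $Q(0)=\underline h$.

By Lemma A.2, $Q'\in H$ and $I''(Q)[Q',Q']=0$. The function $Q'$ is continuous, odd and not identically zero. Thus $w=|Q'|$ belongs to $H$ and $w(0)=0$.

Taking the absolute value changes only the nonlocal part of the second variation. Since $(|a|-|b|)^2-(a-b)^2=-4(a_+b_-+a_-b_+)$,
$$I''(Q)[w,w]=-4\iint(Q')_+(x)\,(Q')_-(x')\,k(x-x')\,dx\,dx'<0.\tag{4.1}$$
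The equation for $Q$ and (2.1) also give
$$J'(Q)w=\int\big(g(Q)-Qg'(Q)\big)w<0.$$
For small $\varepsilon>0$, the function $v=Q-\varepsilon w$ therefore satisfies
$$I(v)<c,\qquad J(v)>0,\qquad v(0)=\underline h.$$
Since $\mathcal W$ is open, it contains $(1+\delta)v$ for small $\delta>0$. ∎

The integral in (4.1) is absent for $-d^2/dx^2$. This is the step at which the construction fails for the ordinary differential equation.

### 4.2. Adding a large power

From now on in this section we assume (L), and $g_t$ is a family.

**Lemma 4.2.** *Let $t_i\to t$, $p_i\to\infty$ and $h_i>0$. Let $\tilde c_i$ be the least action for $g_{t_i}(y)+(y_+/h_i)^{p_i}$. If $v\in\mathcal W_t$ is continuous and $v(0)>\limsup h_i$, then*
$$\limsup\tilde c_i\le I_t(v)<c(t).$$

*Proof.* We have $\int(v_+/h_i)^{p_i}v\to\infty$. For large $i$, the projection of $v$ onto the new Nehari manifold is therefore $\tau_iv$ with $\tau_i<1$. Also $J_{t_i}(v)>0$, so
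$$\tilde c_i\le I_{t_i}(\tau_iv)\le I_{t_i}(v)\to I_t(v).\qquad∎$$

**Proposition 4.3.** *Let $g_t$, $t\in T=[0,1]^{n-1}$, be $n$-split. There is a continuous function $h:T\to(0,\infty)$ such that, for every sufficiently large $p$, the family*
$$g_t(y)+t_{n+1}\Big(\frac{y_+}{h(t)}\Big)^p,\qquad(t,t_{n+1})\in T\times[0,1],\tag{4.2}$$
*is $(n+1)$-split.*

*Proof.* *Step 1. Choice of the height.* By Lemmas 2.1 and A.2, $\underline h(t)$ is upper semicontinuous. Since $c$ is continuous, the condition $v\in\mathcal W_t$ is open in $t$, so $\overline h(t)$ is lower semicontinuous. By Lemma 4.1, near each point of $T$ some constant lies strictly between these two functions. A partition of unity gives a continuous $h$ with
$$\underline h(t)<h(t)<\overline h(t).$$

Let $u\in\mathcal C$ be a ground state for (4.2), with $p\ge q$ and action $\tilde c$. Put
$$\lambda=t_{n+1}h(t)^{-p},\qquad\theta=\frac{\lambda\int u^{p+1}}{\|u\|^2}\in[0,1].$$
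Since $\beta\|u\|^2\le\tilde c\le c(t)$, we have, with $C$ independent of $p$,
$$\|u\|\le C,\qquad J_t(u)=\theta\|u\|^2,\qquad I_t(u)=\tilde c+\frac{\theta\|u\|^2}{p+1}\le c(t)+\frac Cp.\tag{4.3}$$
Here $I_t$, $J_t$ and $\mathcal Z$ refer to the original family. Lemma 2.1 gives the following consequence.

(∗) For each $\varepsilon>0$ there is $\delta>0$ such that $\theta\le\delta$ and $p\ge1/\delta$ imply $\operatorname{dist}((t,u),\mathcal Z)\le\varepsilon$.

*Step 2. A gap for $\theta$.* We claim that there is $\theta_0>0$ such that, along every sequence of such ground states,
$$p_i\to\infty\ \text{ and }\ \theta_i\le\theta_0\quad\Longrightarrow\quad\theta_i\to0.\tag{4.4}$$

Assume (L1). The set $\mathcal Z$ is compact, $h>\underline h$, and $H$ embeds in $L^\infty$. Hence there are $\varepsilon,\nu>0$ such that $|u|_\infty\le(1-\nu)h(t)$ whenever $(t,u)$ is within distance $\varepsilon$ of $\mathcal Z$. Let $\theta_0$ be the corresponding $\delta$ in (∗). Then, for large $i$,
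$$\theta_i\le\lambda_i|u_i|_\infty^{p_i-1}\le\frac{(1-\nu)^{p_i-1}}{\min h}\to0.$$

Assume (L2), and take $\theta_0=\frac12$. It is enough to consider subsequences with $\lambda_i>0$, $t_i\to t$ and $u_i\rightharpoonup u$. We have
$$\tfrac12\|u_i\|^2\le\int g_{t_i}(u_i)u_i\le C\|u_i\|^{q+1}.$$
Thus $\|u_i\|$ and $\tilde c_i$ are bounded away from zero, and $u\ne0$ by Proposition A.1(ii).

Put $h_i=\lambda_i^{-1/p_i}$. If a subsequence of $h_i$ were bounded, Lemma 4.2, applied to functions of arbitrarily small norm, would give $\tilde c_i\to0$ along it. Hence $h_i\to\infty$. Distinguishing the sets where $u_i\le h_i/2$ and $u_i>h_i/2$, we obtain
$$\lambda_iu_i^{p_i}\le2^{-p_i}+\frac2{h_i}\lambda_iu_i^{p_i+1}\to0\qquad\text{in }L^1_{\rm loc}.$$
So $u$ solves $\mathcal Lu+u=g_t(u)$, and $I_t(u)\ge c(t)$. By (4.3) and the convergence of the nonlinear integrals, $\|u_i\|\to\|u\|$. Consequently
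$$\theta_i\|u_i\|^2=J_{t_i}(u_i)\to J_t(u)=0,$$
which proves (4.4).

*Step 3. The splitting.* Choose $\varepsilon$ so small that the closed $\varepsilon$-neighborhoods of $Z_1,\dots,Z_n$ are disjoint and still satisfy (2.3). In the compact ground state set of (4.2), define
$$\tilde Z_{n+1}=\{\theta\ge\theta_0\},\qquad\tilde Z_j=\{\theta\le\theta_0/2,\ \operatorname{dist}((t,u),Z_j)\le\varepsilon\}\quad(j\le n).$$
These sets are closed and disjoint. By (4.4) and (∗), they cover the ground state set when $p$ is large. Conditions (2.3) hold for $j\le n$, and $t_{n+1}>0$ on $\tilde Z_{n+1}$.

It remains to show that $t_{n+1}<1$ on $\tilde Z_1$ for large $p$. Otherwise there is a sequence with $p_i\to\infty$, $t_i\to t$, $\lambda_i=h(t_i)^{-p_i}$ and $\theta_i\to0$. Lemma 2.1 and (4.3) give $\tilde c_i\to c(t)$. Since $h(t)<\overline h(t)$, this contradicts Lemma 4.2. ∎

## 5. Proof of Theorems 1.1–1.3

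*Proof of Theorem 1.2.* Start from the $1$-split family $y_+^q$ and apply Proposition 4.3 a total of $n-1$ times. Lemma 2.2 gives a parameter with $n$ distinct ground states. This parameter is interior, so all the coefficients are positive. ∎

*Proof of Theorem 1.1.* Use Proposition 3.3 if $N>2s$. If $N\le2s$, use Proposition 4.3 with the single function $y_+^q$. In both cases (1.2) is a $2$-split family over an interval of values of $\lambda$, once $p$ is close enough to $p^*$. Lemma 2.2 gives an interior value $\lambda_p$, a ground state $u_p$ in the first part and a ground state $v_p$ in the second.

*Step 1. Assertions 1 and 2.* Suppose that $|u_p|_2=|v_p|_2$. The first identity in (3.1) gives $\|u_p\|=\|v_p\|$. The second identity and $J=0$ form a linear system for $\int u^{q+1}$ and $\lambda\int u^{p+1}$, which is nonsingular because $A_q\ne A_p$. Thus $u_p$ and $v_p$ have the same $\sigma$ and the same $\theta$. This contradicts the definition of the two parts. Assertion 2 follows from Proposition 2.3.

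*Step 2. Local continuation.* Suppose that assertion 3 is false. Consider
$$g_{a,b}(y)=ay_+^q+by_+^p,\qquad(a,b)\in D=[0,1]\times[\lambda_p,\infty).$$
Let $\Sigma$ be the set of triples $(a,b,u)$ for which $u\in\mathcal C\setminus\{0\}$ is a solution of Morse index one. For $a>0$, multiplication of $u$ by a constant reduces the equation to (1.2) with
$$\lambda=ba^{-(p-1)/(q-1)}\ge\lambda_p.$$
For $a=0$, Theorem A applies. Hence every element of $\Sigma$ is nondegenerate.

Fix $(a,b,u)\in\Sigma$. The operator $I''(u)$ is a compact perturbation of the identity and has no radial kernel. The implicit function theorem gives a locally unique $C^1$ family of radial solutions $\tilde u$ for nearby parameters. We check that this family lies in $\Sigma$, writing $\tilde I$ and $\tilde\pi$ for the perturbed objects.

Let $z=\tilde\pi(\tilde u^*)$, with the rearrangement of Proposition A.1. Then $\tilde I(z)\le\tilde I(\tilde u)$. Also $z\to u$ in $H$ as the parameters approach $(a,b)$, because $\tilde u^*\to u$ in $L^2$ and $\|\tilde u^*\|\le\|\tilde u\|$.

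Put $d=z-\tilde u$. Both $z$ and $\tilde u$ lie on the perturbed Nehari manifold, so $I''(u)[u,d]=o(\|d\|)$. Since $I''(u)[u,u]<0$ and the index is one, $I''(u)$ is coercive on the radial functions $\phi$ with $I''(u)[u,\phi]=0$. Taylor's formula gives
$$0\ge\tilde I(z)-\tilde I(\tilde u)=\tfrac12I''(u)[d,d]+o(\|d\|^2)\ge C^{-1}\|d\|^2.$$
Thus $\tilde u=z\in\mathcal C$.

On the whole of $H$, the form $I''(u)$ is coercive on a subspace of codimension $N+1$, and so is $\tilde I''(\tilde u)$. The latter form has a negative direction, and its kernel contains the $N$ functions $\partial_j\tilde u$ by Lemma A.2. Its index is therefore one. We conclude that $\Sigma\to D$ is a local homeomorphism.

*Step 3. Global continuation.* Consider a sequence in $\Sigma$ with bounded parameters and bounded action. By (2.2) and Proposition A.1(ii), a subsequence converges in $H$ to a solution. The limit is nonzero, as in Lemma 2.1. Its index is at most one by semicontinuity, and at least one because $I''(u)[u,u]<0$.

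Hence a path in $D$ lifts to $\Sigma$ as long as the action $E$ stays bounded. Lifts are unique, so lifts starting at distinct points never meet. Along a lift,
$$dE=-\frac{da}{q+1}\int u^{q+1}-\frac{db}{p+1}\int u^{p+1}.$$

Start from $u_p$ and from $v_p$. First keep $a=1$ and increase $b$. The action decreases, so both lifts exist for all $b\ge\lambda_p$. From $y^{q+1}\le\frac12y^2+Cy^{p+1}$ and $J(u)=0$ we get
$$E\le\tfrac12\|u\|^2\le(C+b)\int u^{p+1}.$$
Thus $\partial_bE\le-E/((p+1)(C+b))$, and $E\to0$ as $b\to\infty$.

Now fix a large $b$ and decrease $a$ from $1$ to $0$. By (2.2), $|\partial_aE|\le CE^{(q+1)/2}$, with $C$ independent of $b$. The initial action is small, so $E\le1$ along both lifts. At $a=0$ we obtain two distinct solutions of Morse index one in $\mathcal C$ for a pure power. This contradicts Theorem A. ∎

*Proof of Theorem 1.3.* We start from $y_+^q$ and add one ground state at a time. Let $g$ be the admissible function already constructed. By Lemma 4.1, we can choose $h\in(\underline h,\overline h)$. Take a smooth function $\chi$ that is positive on $(0,1)$ and zero elsewhere, and set
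$$\psi(y)=\int\chi(z)(y-h-z)_+^q\,dz.$$
This function is smooth and convex, satisfies (2.1) with $P=q$, and is positive exactly for $y>h$.

The least action $c(a)$ for $g+a\psi$ is continuous and nonincreasing in $a\ge0$. Choose a continuous $v\in\mathcal W$ with $v(0)>h$. For large $a$, its Nehari projection is $\tau v$ with $\tau<1$, so $c(a)\le I(v)<c(0)$. Thus
$$a_*=\max\{a\ge0:c(a)=c(0)\}$$
is well defined.

The ground states for $g$ lie below $h$, so they are also ground states for $g+a_*\psi$. For $a>a_*$, every $u\in\mathcal G(a)$ has $u(0)>h$; otherwise it would lie on the Nehari manifold of $g$ with action below $c(0)$. Let $a\downarrow a_*$. Lemmas 2.1 and A.2 give $u\in\mathcal G(a_*)$ with $u(0)\ge h>\underline h$. This is a new ground state, and $g+a_*\psi$ has all the required properties. ∎

### 5.1. Asymptotic consequences

*Proof of Corollary 1.4.* Below, $\theta$ and $\sigma$ refer to $v_p$.

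(1) The statements about $L^2$ norms follow from Proposition 3.3 and Lemma 3.2. Step 2 of that lemma gives
$$1-\theta=\|v_p\|^{q-1}\int w_p^{q+1}\to0.$$
Hence $c=(\frac12-\frac1{p+1}+o(1))\|v_p\|^2$. For fixed $\varphi\ge0$ with $\|\varphi\|=1$, dropping the lower power gives
$$c\le\Big(\frac12-\frac1{p+1}\Big)\Big(\lambda_p\int\varphi^{p+1}\Big)^{-2/(p-1)}.$$
Since $\theta=\lambda_p\|v_p\|^{p-1}\int w_p^{p+1}$, it follows that $\int w_p^{p+1}\ge(1-o(1))\int\varphi^{p+1}$. Hölder's inequality and $|w_p|_2\le1$ then yield
$$\liminf|w_p|_{2^*}\ge|\varphi|_{2^*}.$$
By scaling, the supremum of the right-hand side is the best Sobolev constant. Since $\mathcal E(w_p)\to1$, this proves (1).

For $N\le2s$, let $I$, $J$, $c$ and $\mathcal W$ refer to $y_+^q$, and put $h_p=\lambda_p^{-1/p}$. By (4.4), Lemma 2.1 and Theorem A, $u_p\to Q$. The common action of $u_p$ and $v_p$ therefore tends to $c$. Lemma 4.2 and the inequality $\theta_0\le\theta\le\lambda_pv_p(0)^{p-1}$ give
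$$\liminf h_p\ge\overline h,\qquad v_p(0)\ge(1-o(1))h_p.\tag{5.1}$$

(2) Here $\overline h=\infty$, so $v_p(0)\to\infty$. A nonzero weak limit of $v_p$ would force $\theta\to0$ along a subsequence, as in Step 2 of Proposition 4.3. Hence $v_p\rightharpoonup0$.

(3) Here $v_p(0)$ is bounded, and so is $h_p$. Pass to a subsequence with $v_p\rightharpoonup v$, $h_p\to h$ and $\|v_p\|^2\to\|v\|^2+d$. By (5.1), $v(0)\ge h\ge\overline h$. Since $J(v_p)>0$, (4.3) gives
$$I(\tau v)\le c-\tfrac12\tau^2d\qquad(0<\tau\le1).$$
If $d>0$, this segment avoids $\mathcal N$, so $v\in\mathcal W$. That is impossible, because every element of the open set $\mathcal W$ has value less than $\overline h$ at the origin.

Thus $v_p\to v$ in $H$, $I(v)\le c$ and $J(v)\ge\theta_0\|v\|^2>0$. It follows that $\tau v\in\mathcal W$ for $0<\tau<1$, and so $v(0)=h=\overline h$. Lemma 4.1 gives $\overline h>Q(0)$.

A function $u$ near $v$ with $u(0)=\overline h$ has $J(u)>0$ and does not belong to $\mathcal W$. Hence $I(u)\ge c\ge I(v)$. The Lagrange multiplier rule gives $I'(v)=\mu\delta_0$, and $\mu\overline h=J(v)>0$. ∎

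## Appendix A. Rearrangement, regularity and deformation

In setting (F), the operator $((-\Delta)^s+1)^{-1}$ is convolution with a positive, radially decreasing kernel $K$. It satisfies $|K|_1=1$ and $K\in L^r$ for $1\le r<\frac N{N-2s}$; see [10, Appendix C].

For admissible $g$, let $S(u)=(\mathcal L+1)^{-1}g(u)$, so that $\nabla I(u)=u-S(u)$ in $H$. We write $u^*$ for the symmetric decreasing rearrangement of $u_+$. The classical rearrangement inequalities used below are in [13].

**Proposition A.1.**

(i) *If $u\in H$, then $u^*\in\mathcal C$ and $\|u^*\|\le\|u\|$.*

(ii) *A bounded sequence $u_i\in\mathcal C$ has a subsequence that converges to some $u\in\mathcal C$ weakly in $H$ and strongly in $L^r$ for $2<r<p^*+1$. If $t_i\to t$ in a family, then $g_{t_i}(u_i)\to g_t(u)$ in $H^*$, and the integrals of $g_{t_i}(u_i)u_i$ and $G_{t_i}(u_i)$ converge to the corresponding integrals for $u$.*

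(iii) *$S(\mathcal C)\subset\mathcal C$.*

*Proof.* (i) Taking the positive part does not increase the norm. For the local term, use the Pólya–Szegő inequality. For the nonlocal term, apply the Riesz inequality with the integrable kernel $\min\{k,R\}$ and let $R\to\infty$.

(ii) Choose $r<r_1<p^*+1$. Monotonicity gives $u_i(x)\le C\min\{|x|^{-N/2},|x|^{-N/r_1}\}$, and this majorant belongs to $L^r$. Helly's theorem and dominated convergence give convergence in $L^r$. The other assertions follow from (2.1).

(iii) The function $S(u)$ is the unique minimizer of $\frac12\|v\|^2-\int g(u)v$. If $u\in\mathcal C$, then (i) and the Hardy–Littlewood inequality show that $S(u)^*$ is also a minimizer. ∎

**Lemma A.2 (Regularity).** *Every solution $u\in\mathcal C\setminus\{0\}$ is positive, bounded and continuous. Moreover, $\partial_ju\in H$ and $I''(u)[\partial_ju,\cdot\,]=0$. Within a family, convergence of the parameters and convergence of such solutions in $H$ imply uniform convergence.*

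*Proof.* In (L), we have $g(u)\in L^2$, and (1.3) gives $\|u\|_{H^1}\le C|g(u)|_2$. The same estimate for differences gives the last assertion.

In (F), $u=K*g(u)\le CK*(u+u^P)$. Fix
$$0<\gamma<\frac{2s}N-\frac{P-1}{2^*}.$$
By Young's inequality, a bound in $L^r$ with $r\ge2^*$ gives a bound in $L^{r'}$ with $1/r'=(1/r-\gamma)_+$. After finitely many steps, $|u|_\infty$ is bounded in terms of $\|u\|$. Since $K\in L^1$, solutions that are bounded in $H$ are uniformly equicontinuous. This gives the last assertion.

Still in (F), $g$ is Lipschitz on the range of $u$. Thus $u\in H^\alpha$ with $\alpha\le1$ implies $u\in H^{\alpha+2s}$. In both settings we obtain $u,g(u)\in H^1$, and then
$$(\mathcal L+1)\partial_ju=g'(u)\partial_ju\in L^2.$$

Finally, suppose that $u$ vanishes outside a ball. Testing the equation with a nonzero smooth $\varphi\ge0$ compactly supported there gives $\iint u(x')\varphi(x)k(x-x')\,dx\,dx'=0$. This is impossible because $k>0$. ∎

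**Lemma A.3 (Deformation).** *Let $E,\rho>0$ and $\mathcal M^E=\{u\in\mathcal M:I(u)\le E\}$. There are $\alpha>0$ and a continuous map $\eta:\mathcal M^E\to\mathcal M^E$ that fixes all solutions and satisfies*
$$\|\eta(u)-u\|\le\rho,\qquad I(\eta(u))\le I(u)-\frac\alpha2\|\nabla I(u)\|^2.\tag{A.1}$$
*Every sequence in $\mathcal M^E$ with $\nabla I\to0$ has a subsequence converging to a solution in $\mathcal M^E$.*

*Proof.* The set $\mathcal M^E$ is closed, bounded and bounded away from zero. The last assertion follows from $u=S(u)+\nabla I(u)$ and Proposition A.1(ii).

Put $w=\nabla I(u)$ and $v=u-\alpha w=(1-\alpha)u+\alpha S(u)$, with $0<\alpha<1$. By Proposition A.1(iii), $v\in\mathcal C\setminus\{0\}$. Define $\eta(u)=\pi(v)$.

Since $g(y)/y^q$ is nondecreasing, $\tau=\tau(v)$ lies between $1$ and
$$\Big(\|v\|^2\Big/\int g(v)v\Big)^{1/(q-1)}.$$
Thus $\tau=1+O(\alpha\|w\|)$ uniformly on $\mathcal M^E$, for small $\alpha$. We have $\eta(u)-u=(\tau-1)u-\tau\alpha w$ and $I'(u)u=0$. As $I''$ is bounded on bounded sets,
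$$I(\eta(u))\le I(u)-\tau\alpha\|w\|^2+C\alpha^2\|w\|^2.$$
Both inequalities in (A.1) follow when $\alpha$ is small. ∎
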